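\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Conf}{\mathbf{C}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\Hv}{Hv}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Rel}{Rel}
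\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The stable range for spaces of smooth hypersurface sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational cohomology ring of the space of smooth degree $d$ hypersurface sections of a smooth projective $n$-fold is stable up to degree $3nd-O(1)$, in every characteristic. The slope $3n$ is optimal. For $\PP^n$ with $n\geq 3$ and $d$ large we find the first unstable degree exactly. For plane curves of large degree it is $6d-18$, except that it might be $6d-17$ when $d\equiv 1 \bmod 4$. The first unstable classes come from plane cubics and include the motives of level one cusp forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this work, we determine how far homological stability extends for spaces of smooth hypersurfaces, and we identify the classes that end it.

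Fix a smooth connected projective variety $X$ of dimension $n\geq1$ over an algebraically closed field $\kappa$, and an ample line bundle $\mc L$. Put $V_d=H^0(X,\mc L^d)$, and let $U_d\subset V_d$ consist of the sections with smooth zero scheme. Cohomology has coefficients in $\Ql$, with $\ell$ invertible in $\kappa$. For large $d$, the pairs $(x,f)$ with $f$ singular at $x$ form a subbundle $I\subset X\times V_d$ of corank $n+1$. Since $H^{2n+1}(X)=H^{2n+2}(X)=0$, there is a unique class $\omega\in H^{2n+1}((X\times V_d)\setminus I)(n+1)$ with residue $1$. The map $\xi\mapsto\int_X\xi\cup\omega$ extends to a homomorphism of graded-commutative rings
\[ \Phi:\Sym\big(H^{\bullet-1}(X)(-1)\big)\longrightarrow H^\bullet(U_d). \]

Vakil and Wood \cite{VW} conjectured that $H^i(U_d)$ stabilizes as $d\to\infty$. Over $\mathbb C$, Tommasi \cite{Tom} proved this for $\PP^n$ in the range $i<(d+1)/2$, and Aumonier \cite{Aum} identified $H^\bullet(U_d)$ with the source of $\Phi$ in the range $i<(d-1)/2$ for any very ample $\mc L$. Das and Howe \cite{DH} treated every characteristic, computing the weight-graded pieces of $H_i(U_d)$ for $d\gg_i0$. Our first result is the following.

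\begin{maintheorem}\label{thm.A}
Let $e\geq1$ be an integer such that $H^1(C,\mc O_C)=0$ for every reduced curve $C\subset X$ of $\mc L$-degree less than $e$. There is a constant $c=c(X,\mc L,e)$ such that, for $d\gg0$, the map $\Phi$ is an isomorphism in degrees $i\leq ned-c$. In particular, if $\mc L$ is very ample, it is an isomorphism in degrees $i\leq 3nd-c$.
\end{maintheorem}

For $(X,\mc L)=(\PP^n,\mc O(1))$ the source of $\Phi$ is isomorphic to $H^\bullet(\mathrm{GL}_{n+1})$. Let $u(n,d)$ be the first degree in which $\Phi$ is not an isomorphism, and put
\[ m_0=\lceil 3d/2\rceil,\qquad i_0=\begin{cases}3n(d-2)-6& d\text{ even},\\ 3n(d-2)+n-8& d\text{ odd}.\end{cases} \]
Write $S[k]$ for Deligne's Galois representation attached to the level one cusp forms of weight $k$ \cite{Del69}. It is pure of weight $k-1$, and non-zero for even $k\geq16$.

\begin{maintheorem}\label{thm.B}
Let $n\geq2$ and let $d$ be sufficiently large.
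\begin{enumerate}
\item If $d\not\equiv1\bmod4$, then $u(n,d)=i_0$. The group $H^{i_0}(U_d)$ has the subquotient $\Ql(3n+6-(n+1)m_0)$ if $d\equiv0\bmod 4$, and the subquotient $S[m_0+1](-i_0/2)$ if $d\equiv2,3\bmod4$.
\item If $d\equiv1\bmod4$, then $u(n,d)=i_0+1$ for $n\geq3$, and $u(2,d)\in\{i_0,i_0+1\}$.
\end{enumerate}
\end{maintheorem}

Over $\mathbb C$ and for $d\geq3$, Peters and Steenbrink \cite{PS} proved that $H^\bullet(U_d)\cong H^\bullet(\mathrm{GL}_{n+1})\otimes H^\bullet(U_d/\mathrm{GL}_{n+1})$. Thus $u(n,d)$ is also the first positive degree in which the moduli space of smooth hypersurfaces has rational cohomology.

\begin{remark}
The closest earlier work is by I.~Banerjee \cite{IB24}. He used curves of small degree to bound the error in Vakil and Wood's limit in the Grothendieck ring, and for $\PP^n$ he found an error term governed by plane cubics and the cohomology of $\mc M_{1,1}$. That geometric picture underlies our proofs. He also states, without proof, the cohomological range $i\leq nd/2$ for $\PP^n$, and leaves open the optimal range and the first unstable class. That collinear configurations should not limit the range was noted in \cite{Tom}, following Vassiliev \cite{Vas}. For $n=1$, see \cite{IB20,OB}.
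\end{remark}

\begin{remark}
We do not decide between the two values of $u(2,d)$ for $d\equiv1\bmod4$, and we do not make $c$ or the lower bound on $d$ explicit. Although $d=4$ is not covered, Theorem \ref{thm.B} evaluated at $(n,d)=(2,4)$ gives $\Ql(-6)$ in degree $6$. This matches Looijenga's class on the moduli space of smooth plane quartics \cite{Loo}.
\end{remark}

\subsection{The origin of the slope}
Here is a heuristic. Inclusion-exclusion builds $H_\bullet(U_d)$ from the pairs $(Z,f)$ with $Z$ a finite set of singular points of $f$. Such sets begin to impose dependent conditions when about $k=d\deg C/2$ of their points lie on a curve $C$. The sign cohomology of $k$ points on a curve lies in degree about $k$, which places these sets in homological degree about $2nk=nd\deg C$. When $H^1(C,\mc O_C)=0$ their contribution cancels.

To turn this into a proof, we must preserve the cancellation while stratifying by the number of conditions imposed. We must also control the truncation of inclusion-exclusion on the sections that are singular along a whole curve.

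\subsection{Outline}
In \S\ref{s.prelim} we prove a cancellation lemma and set up truncated inclusion-exclusion. In \S\ref{s.points} we compute the conditions imposed by $O(d)$ double points, and in \S\ref{s.sieve} we convert this into a cohomological estimate. Theorem \ref{thm.A} is proved in \S\ref{s.stability} and Theorem \ref{thm.B} in \S\ref{s.unstable}.

\section{Preliminaries}\label{s.prelim}

\subsection{Connectivity}
We work in the stable $\infty$-category of constructible $\Ql$-complexes \cite{BS}. Tate twists are sometimes omitted when they play no role. For a complex $M$ of vector spaces put $H_i(M)=H^{-i}(M)$ and $\con M=\inf\{i:H_i(M)\neq0\}$. For a complex $\mc F$ on a variety $Y$ put $\con(Y,\mc F)=\con R\Gamma_c(Y,\mc F)$. Excision and the Leray spectral sequence give three rules.
\begin{enumerate}
\item If $Y$ is stratified, then $\con(Y,\mc F)$ is at least the minimum over the strata.
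\item If $Y'\subset Y$ is open, then $\con(Y',\mc F)\geq\min(\con(Y,\mc F),\con(Y\setminus Y',\mc F)-1)$.
\item For a morphism $Y\to S$, we have $\con(Y,\mc F)\geq\min_{s\in S(\kappa)}\con(Y_s,\mc F)-2\dim S$.
\end{enumerate}

\subsection{Sign cohomology}
Let $\Conf^k(Y)$ be the space of $k$-element subsets of a quasi-projective variety $Y$, with its sign local system $\sgn$. Then
\begin{equation}\label{eq.sign}
H_c^\bullet(\Conf^k(Y),\sgn)=H_c^\bullet(Y^k)[\sgn]=\Lambda^kH_c^\bullet(Y),
\end{equation}
where the exterior power is graded, and the same holds relative to a base \cite[\S7.2]{DH}. This group vanishes if $Y$ is $\Aff^1$ or $\PP^1$ and $k\geq3$. If $Y$ is irreducible of dimension $n\geq 1$, it lies in degrees at most $(2n-1)k+1$.

The next lemma is a form of square-root cancellation for the M\"obius function. See \cite{Saw} for related results on $\Aff^1$, and \cite{Katz} for convolution arguments of this kind.

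\begin{lemma}\label{lem.cancel}
Let $a_i:\Gamma_i\to G$, for $1\leq i\leq r$, be morphisms from smooth connected curves to a commutative algebraic group. Let $a:\prod\Conf^{k_i}(\Gamma_i)\to G$ sum the images of all the points. Then $Ra_!\sgn$ lies in perverse degrees, and hence in ordinary degrees, at most $r+\sum k_i$.
\end{lemma}

\begin{proof}
By \eqref{eq.sign}, $Ra_!\sgn$ is the $!$-convolution of the complexes $\Lambda^{k_i}(Ra_{i!}\Ql)$, with exterior powers also formed for $!$-convolution. It suffices to show that convolution with one such complex raises the top perverse degree by at most $k_i+1$. Drop the index $i$, choose $x\in\Gamma$, and let $j:\Gamma\setminus x\to\Gamma$ be the inclusion. There is a triangle
\[ \delta_{a(x)}[-2]\to Ra_!\Ql\to\mc N:=Ra_!Rj_*\Ql. \]
Since $\Lambda^2(\delta_{a(x)}[-2])=0$, the complex $\Lambda^kRa_!\Ql$ is an extension of $\Lambda^k\mc N$ by a translate of $(\Lambda^{k-1}\mc N)[-2]$. So we need only show that convolution with $\mc N[1]$ preserves ${}^pD^{\leq0}$.

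Let $\mc F\in{}^pD^{\leq0}(G)$. The automorphism $(y,g)\mapsto(y,a(y)+g)$ of $\Gamma\times G$ gives $\mc N[1]*\mc F=R\mathrm{pr}_{2!}R(j\times1)_*\mc F'$ with $\mc F'\in{}^pD^{\leq0}((\Gamma\setminus x)\times G)$. Let $\overline\Gamma$ be the smooth completion. Since $x$ is disjoint from $\overline\Gamma\setminus\Gamma$, the same complex is obtained by extending $\mc F'$ by zero to $(\overline\Gamma\setminus x)\times G$ and applying $R\mathrm{pr}_{2*}$. This projection is affine, so its direct image preserves ${}^pD^{\leq0}$ by Artin's theorem \cite[4.1.1]{BBD}.
\end{proof}

\subsection{Truncated inclusion-exclusion}\label{ss.tower}
We repackage the sign complex of O.~Banerjee \cite{OB}, \cite[\S6.5]{DH}. For a proper map $\pi:I\to V$, form the triangle $\mc K\xrightarrow{\epsilon}\Ql\to R\pi_*\Ql$ and put
\[ \mc S_k=\Sym^k\mc K,\qquad \mc A_k=\Sym^k(R\pi_*\Ql[-1])=(R\pi^k_*\Ql)[\sgn][-k], \]
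where $\pi^k$ is the $k$-fold fiber power. Applying $\epsilon$ to one tensor factor gives the Koszul triangle
\begin{equation}\label{eq.koszul} \mc A_k\to\mc S_k\xrightarrow{\tau}\mc S_{k-1}. \end{equation}
Off the image of $\pi$ we have $\mc S_k=\Ql$. If $\epsilon$ vanishes after some base change, then so does $\tau$, and $\mc S_k$ becomes a summand of $\mc A_k$. This applies at each point of the image of $\pi$. If the fiber at such a point has at most $k$ points, the stalk of $\mc S_k$ is $\Lambda^k\tilde H^0[-k]=0$.

From now on $V=V_d$, $N=\dim V$, $U=U_d$, $\Sigma=V\setminus U$, and $I$ is the incidence variety. For $Y\subset V$ locally closed, write
\[ \langle\mc M\rangle_Y=R\Gamma_c(Y,\mc M)(N)[2N],\qquad T_k(Y)=\langle\mc S_k\rangle_Y,\qquad A_k(Y)=\langle\mc A_k\rangle_Y, \]
omitting $Y$ when $Y=V$. We have $H_i\langle\Ql\rangle_U=H_i(U)$, and there are triangles, compatible with $\tau$,
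\begin{equation}\label{eq.excision} \langle\Ql\rangle_U\to T_k\to T_k(\Sigma). \end{equation}

Put $W=R\Gamma(X)(n+1)[2n+1]$, so that $\con\Sym^kW\geq2k-1$. The complex $\mc K$ is the compactly supported direct image of $\Ql$ from $(X\times V)\setminus I$. Hence $\omega$ defines a map from $\mc K$ to the constant complex $W$. Its restriction to $R\pi_*\Ql[-1]$ is, up to sign, the Gysin map of $I\subset X\times V$. The symmetric powers of $(\epsilon,\omega):\mc K\to\Ql\oplus W$ give maps, compatible with \eqref{eq.koszul},
\begin{equation}\label{eq.compare} T_k\to\bigoplus_{j\leq k}\Sym^jW,\qquad \theta_k:A_k\to\Sym^kW. \end{equation}
On $U$ the $j$th component of the first map is $\binom kj\omega^j$. So $H_\bullet(U)\to H_\bullet(\Sym^jW)$ is a non-zero multiple of the transpose of the $j$th component of $\Phi$.

\section{Double points and curves of small degree}\label{s.points}

In this section we show that the conditions imposed by $O(d)$ double points are controlled by a line bundle on a curve of bounded degree. A Cayley--Bacharach theorem in the same spirit is proved in \cite{IB24}.

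Fix $\alpha=ne+1$. All finite sets $Z\subset X$ will have $|Z|\leq\alpha d$, and $d$ will be large. ``Bounded'' and $O(1)$ refer to constants depending only on $(X,\mc L,e)$. A \emph{curve} in $X$ is a reduced closed subscheme of pure dimension one, possibly empty. Curves of bounded degree form a bounded family. So do the sheaves obtained from their ideals, and the ideals of boundedly many points, by products, kernels and cokernels \cite{Gro}. In particular, Serre vanishing is uniform for these sheaves, and such curves have boundedly many singular points.

For a component $\Gamma$ of a curve $C$ we write
\[ \Gamma^\circ=\Gamma\setminus\Sing C,\qquad k_\Gamma=|Z\cap\Gamma^\circ|,\qquad d_\Gamma=d\deg\Gamma. \]

\subsection{Heavy curves}

\begin{lemma}\label{lem.separate}
There are constants $E\geq3$ and $0<\varepsilon<1/4$ with the following property. Let $z\in Z$, and suppose that $|Z\cap\Gamma|\leq\varepsilon d_\Gamma$ for each integral curve $\Gamma\ni z$ of degree at most $E$. Then, for some $j\leq d/4$, a section of $\mc L^j$ vanishes on $Z\setminus z$ but not at $z$.
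\end{lemma}

\begin{proof}
Embed $X$ by a power $\mc L^a$. Put $R=16a\alpha$, $E=(2R)^n\deg X$ and $\varepsilon=1/(16aE)$. Start with $Z'=Z\setminus z$. If $Z'\cup z$ imposes more than $2R^2$ conditions on forms of degree $2R$, one such form vanishes at $2R^2$ points of $Z'$ but not at $z$. Remove those points and repeat. The forms used have total degree at most $\alpha d/R=d/(16a)$.

When this stops, let $Y\subset X$ be the common zero locus of the forms of degree $2R$ vanishing on $Z'\cup z$. It imposes at most $2R^2<\binom{2R+2}2$ conditions, so $\dim Y\leq1$. By B\'ezout's inequality its components have total degree at most $E$. Those that miss $z$ lie on a hypersurface of degree at most $E$ missing $z$. Those through $z$ contain at most $\varepsilon dE=d/(16a)$ points of $Z'$, and we use one linear form for each. The product of all these forms has $\mc L$-degree at most $d/8+aE$.
\end{proof}

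\begin{definition}
Let $\mu\geq\varepsilon d$. An integral curve $\Gamma$ is \emph{$\mu$-heavy} for $Z$ if $\deg\Gamma\leq E$ and $|Z\cap\Gamma|>\mu\deg\Gamma$. Let $\Hv_\mu(Z)$ be the union of these curves, and put
\[ \psi_\mu(Z)=\sum_{\Gamma\subset\Hv_\mu(Z)}\big(|Z\cap\Gamma|-\mu\deg\Gamma\big),\qquad Y_\mu=\{Z\in\Conf^k(X):\Hv_\mu(Z)\neq\emptyset\}. \]
\end{definition}

We have $\deg\Hv_\mu(Z)\leq\alpha/\varepsilon+1$. Otherwise some union of heavy curves would have a degree $g$ exceeding this bound by at most $E$, and would contain $\mu g-O(1)>\alpha d$ points of $Z$.

\begin{lemma}\label{lem.psi}
If $\mu$ is irrational, then $\psi_\mu$ is upper semicontinuous on $\Conf^k(X)$. In particular $Y_\mu$ is closed. On each level set, $Z\mapsto\Hv_\mu(Z)$ is, up to a universal homeomorphism, a morphism to a Chow variety of bounded dimension.
\end{lemma}

\begin{proof}
The level sets and the graph of $\Hv_\mu$ are constructible. Let $Z$ specialize to $Z_0$ along a trait, and let the cycle $\Hv_\mu(Z)$ specialize to $C_0$. The sum of $|Z_0\cap\Gamma|-\mu\deg\Gamma$ over the components $\Gamma$ of the support of $C_0$ is at most $\psi_\mu(Z_0)$. Since $\mu$ is irrational, equality holds only if this support is $\Hv_\mu(Z_0)$. If $C_0$ is reduced, the sum is at least $\psi_\mu(Z)$. If not, the degree of the support drops, and the sum is at least $\psi_\mu(Z)+\mu-O(1)>\psi_\mu(Z)$.

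Thus $\psi_\mu(Z_0)\geq\psi_\mu(Z)$, with equality only if $C_0=\Hv_\mu(Z_0)$. Over a level set the graph is therefore closed, so its projection is proper and bijective on geometric points.
\end{proof}

\subsection{The conditions imposed by double points}

\begin{lemma}\label{lem.vanish}
Let an ideal $\mc J\subset\mc O_X$ and a curve $C$ range over bounded families. There is a constant $c_1$ such that $H^1(X,\mc J\mc I_Z^j\mc L^d)=0$ whenever $j\in\{1,2\}$, $Z\subset C$, and $j|Z\cap\Gamma|\leq d_\Gamma-c_1$ for all components $\Gamma$ of $C$.
\end{lemma}

\begin{proof}
Absorb the points of $Z\cap\Sing C$ into $\mc J$, so that $Z$ is a Cartier divisor on $C$. Filter by the ideals $\mc J\mc I_C^i\mc I_Z^{j-i}$ for $0\leq i\leq j$. Serre vanishing applies to the smallest. Each successive quotient is a quotient of $(\mc J\mc I_C^i)|_C(-(j-i)Z)$, hence of a sum of copies of $\mc L^{-a}|_C(-(j-i)Z)$ with $a$ bounded. After twisting by $\mc L^d$, this line bundle has large degree on every component, so its $H^1$ vanishes.
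\end{proof}

For use in \S\ref{ss.truncation}, we also allow a condition along a curve. Put $\sigma=1$ if $n\leq2$ and $\sigma=2$ if $n\geq3$, and put $p=((n+1)\alpha+1)^E$. The letter $B$ will denote a curve of degree at most $pE$ whose components have degree at most $E$. Let $V(Z,B)\subset V$ consist of the sections that are singular on $Z$ and have multiplicity at least $\sigma$ along $B$. Let $J_Z=H^0(\mc L^d\otimes\mc O_X/\mc I_Z^2)$.

\begin{proposition}\label{prop.free}
There is an irrational constant $c_0>0$ such that the following hold with $\lambda=d/2-c_0$ and $\mu_j=jd/2+c_0$.
\begin{enumerate}
\item If $C=B\cup\Hv_\lambda(Z)$, then $V(Z\cap C,B)\to J_{Z\setminus C}$ is surjective.
\item For $j=1,2$, a section singular on $Z$ has multiplicity at least $j$ along $\Hv_{\mu_j}(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $C_1=B\cup\Hv_{\varepsilon d}(Z)\supset C$. Its degree is bounded independently of $c_0$. For $z\in Z\setminus C_1$, Lemma \ref{lem.separate} gives a section $g$ of degree at most $d/4+O(1)$ that vanishes on $C_1\cup(Z\setminus z)$ but not at $z$. The multiples of $g^2$ in $V$ realize every $1$-jet at $z$. It remains to prescribe jets at $Z_1=(Z\cap C_1)\setminus C$. For $c_0$ large, Lemma \ref{lem.vanish} applies with $j=2$ and $\mc J=\mc I_C^2$ to the set $Z_1$ on the closure of $C_1\setminus C$. It shows that $H^0(\mc I_C^2\mc L^d)\to J_{Z_1}$ is surjective.

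(2) On a $\mu_1$-heavy curve $\Gamma$ the section has more than $d_\Gamma$ zeros with multiplicity, so it vanishes. Its derivative is then a section of $(\Omega_X\otimes\mc L^d)|_\Gamma$ vanishing on $Z\cap\Gamma$. As $\Omega_X$ is a subbundle of a sum of copies of a fixed power of $\mc L$, the derivative vanishes if $\Gamma$ is $\mu_2$-heavy and $c_0$ is large.
\end{proof}

For a component $\Gamma$ of a curve $C\supset B$, put
\[ r_\Gamma=\begin{cases}nd_\Gamma&\text{if $\Gamma\subset B$ and $\sigma=2$},\\ d_\Gamma+(n-1)\min(k_\Gamma,d_\Gamma)&\text{otherwise.}\end{cases} \]

\begin{proposition}\label{prop.pic}
Let $C\supset B$ have bounded degree. Let $Z\subset C$ vary with $Z\cap\Sing C$ and all $k_\Gamma$ fixed.
\begin{enumerate}
\item For some morphism $a:C^\sm\to\Pic^0(C)$, the dimension of $V(Z,B)$ depends only on $\sum_{z\in Z\cap C^\sm}a(z)$. In particular it is constant if $H^1(\mc O_C)=0$.
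\item If all components not in $B$ are $\lambda$-heavy, then $\codim V(Z,B)\geq\sum r_\Gamma-O(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $o_\Gamma=\sigma$ for $\Gamma\subset B$. For the other components, put $o_\Gamma=1$ if $2k_\Gamma>d_\Gamma$ and $o_\Gamma=0$ otherwise. Let $\mc J$ be the ideal of functions that are singular on $Z\cap\Sing C$ and have multiplicity at least $o_\Gamma$ along each $\Gamma$. Then $V(Z,B)\subset H^0(\mc J\mc L^d)$. Define $\mc J'\subset\mc J$ in the same way using $\min(o_\Gamma+1,2)$. The quotient $\mc G=\mc J/\mc J'$ is an $\mc O_C$-module. On $\Gamma^\circ$ it is the structure sheaf, the conormal bundle, or zero, according as $o_\Gamma=0,1,2$.

Let $\Delta=\sum(2-o_\Gamma)(Z\cap\Gamma^\circ)$, a Cartier divisor on $C$. Let $Z_0$ be the union of the sets $Z\cap\Gamma^\circ$ with $o_\Gamma=0$. We claim that
\[ 0\to H^0(\mc J'\mc I_{Z_0}\mc L^d)\to V(Z,B)\to H^0(C,\mc G\otimes\mc L^d(-\Delta))\to0 \]
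is exact. Indeed, a section of $\mc J\mc L^d$ lies in $V(Z,B)$ exactly when its image in $\mc G\otimes\mc L^d$ vanishes on $\Delta$ and its $n-1$ normal derivatives vanish at each point of $Z_0$. Sections of $\mc G\otimes\mc L^d$ lift by Serre vanishing. By Lemma \ref{lem.vanish} with $j=1$, sections of $\mc J'\mc L^d$ can have arbitrary normal derivatives on $Z_0$. This proves the claim and gives
\[ \dim V(Z,B)=h^0(\mc J'\mc L^d)-(n-1)|Z_0|+h^0(\mc G\otimes\mc L^d(-\Delta)). \]
The right side depends only on $\mc O_C(\Delta)$. So (1) holds with $a(z)=\mc O_C((2-o_\Gamma)(z-z_\Gamma))$, for base points $z_\Gamma\in\Gamma^\circ$.

Up to $O(1)$, a component contributes $d_\Gamma$ to the codimension of $H^0(\mc J'\mc L^d)$ if $o_\Gamma=0$, and $nd_\Gamma$ otherwise. Passing to the normalization, it contributes at most $\operatorname{rk}_\Gamma(\mc G)\max(d_\Gamma-(2-o_\Gamma)k_\Gamma,0)$ to the last term. Its contribution to $\codim V(Z,B)$ is thus at least $r_\Gamma$ if $o_\Gamma>0$, and at least $(n+1)k_\Gamma$ if $o_\Gamma=0$. In the latter case heaviness gives $2k_\Gamma\geq d_\Gamma-O(1)$, and (2) follows.
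\end{proof}

\section{Inclusion-exclusion over heavy curves}\label{s.sieve}

The locus where $\Hv_\lambda(Z)$ equals a given curve is not a product, because other heavy curves are forbidden. In this section we remove that constraint at a bounded cost in connectivity.

\subsection{Cells and slices}
A \emph{cell along} a curve $C$ is a non-empty subset of $\Conf^k(X)$ obtained by fixing $Z\cap\Sing C$ and all $k_\Gamma$. It has the form
\[ \prod_\Gamma\Conf^{k_\Gamma}(\Gamma^\circ)\times\Conf^{k_0}(X\setminus C),\qquad k_0=|Z\setminus C|, \]
and the cells along $C$ stratify $\Conf^k(X)$. A \emph{slice} along $C$ is a fiber, in a cell, of $Z\mapsto\sum_{z\in Z\cap C^\sm}a(z)$, for some morphism $a$ from $C^\sm$ to a commutative algebraic group. Cells are slices. If $C$ has bounded degree, Lemma \ref{lem.cancel} and \eqref{eq.sign} show that every slice $P$ along $C$ satisfies
\begin{equation}\label{eq.slice} \con(P,\sgn)\geq-\sum k_\Gamma-(2n-1)k_0-O(1). \end{equation}

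\begin{lemma}\label{lem.leaf}
Suppose $C\neq\emptyset$ and $H^1(\mc O_C)=0$. Then some $\Gamma^\circ$ is $\Aff^1$ or $\PP^1$. So $\prod\Conf^{k_\Gamma}(\Gamma^\circ)$ has no compactly supported sign cohomology if all $k_\Gamma\geq3$.
\end{lemma}

\begin{proof}
The components are smooth and rational, and the incidence graph of components and singular points is a forest. Every singular point lies on at least two components, so some component contains at most one singular point.
\end{proof}

Let $P$ be a slice along a curve $C$ of bounded degree, and let $\mu\geq\varepsilon d$ be irrational. Put $P^\circ=\{Z\in P:\Hv_\mu(Z)\subset C\}$. A \emph{$\mu$-enlargement} of $P$ is a non-empty intersection $Q$ of $P$ with a cell along a curve $D\supseteq C$, such that the components of $D$ not in $C$ are $\mu$-heavy on $Q$. We call these components \emph{new}. Extending $a$ by zero to the new components shows that $Q$ is a slice along $D$. It is a cell if $P$ is.

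\begin{lemma}\label{lem.sieve}
The set $P^\circ$ is open in $P$. For any complex $\mc F$ on $P$,
\[ \con(P^\circ,\mc F)\geq\min_Q\con(Q,\mc F)-O(1), \]
where $Q$ runs over the $\mu$-enlargements of $P$. The same bound holds for $P\setminus P^\circ$, using only the enlargements with $D\neq C$.
\end{lemma}

\begin{proof}
The components of $C$ make a constant contribution to $\psi_\mu$ on $P$, and $P\setminus P^\circ$ is the closed set where $\psi_\mu$ exceeds it. Stratify this set by $\psi_\mu$ and map each stratum to the Chow variety as in Lemma \ref{lem.psi}. The fiber over a curve $H$ is stratified by sets $Q^\circ$, where $Q$ is an enlargement along $D=C\cup H\neq C$. Hence
\[ \con(P\setminus P^\circ,\mc F)\geq\min_{D\neq C}\con(Q^\circ,\mc F)-O(1). \]
Also $\con(Q^\circ,\mc F)\geq\min(\con(Q,\mc F),\con(Q\setminus Q^\circ,\mc F)-1)$ for every enlargement $Q$, including $P$. Iterate these inequalities. Each round adds a heavy component, so the number of rounds is bounded.
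\end{proof}

\subsection{The main estimate}
Let $\rho$ be the projection from $\{(Z,f):f\in V(Z,B)\}$ to $\Conf^k(X)$, and put
\[ \mc F_B=R\rho_!\Ql\otimes\sgn(N)[2N-k],\qquad \mc F^\st=\sgn((n+1)k)[(2n+1)k]. \]
On a subvariety where $V(Z,B)$ has constant codimension $r$, the map $\rho$ is a vector bundle and $\mc F_B=\sgn[2r-k]$. By \eqref{eq.sign}, $\theta_k$ is obtained by applying $R\Gamma_c$ to a map $\mc F_\emptyset\to\mc F^\st$ given by a product of Thom classes. This map is an isomorphism where $V\to J_Z$ is surjective. By Proposition \ref{prop.free}, that includes the complement of $Y_\lambda$.

For $Z\in\Conf^k(X)$, let $P_Z$ be the cell along $C=B\cup\Hv_\lambda(Z)$ containing $Z$, and define $P_Z^\circ$ using $\mu=\lambda$. A locally closed $Y\subset\Conf^k(X)$ is \emph{adapted} if it contains $P_Z^\circ$ for each $Z\in Y$. A \emph{test cell} for $Y$ is a $\lambda$-enlargement $Q$ of such a $P_Z$, along some $D\supseteq C$. Using the numbers $k_\Gamma$ and $k_0$ of $Q$, put
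\[ \beta(Q)=2k_0+\sum_{\Gamma\subset D}\beta_\Gamma,\qquad \beta_\Gamma=\begin{cases}2(r_\Gamma-k_\Gamma)&\Gamma\subset C,\\2nk_\Gamma&\Gamma\text{ new.}\end{cases} \]
Call $Q$ \emph{null} if $\Lambda^{k_0}H_c^\bullet(X\setminus D)=0$, or if $H^1(\mc O_D)=0$ and $k_\Gamma\geq3$ for some $\Gamma^\circ$ isomorphic to $\Aff^1$ or $\PP^1$.

\begin{proposition}\label{prop.estimate}
If $Y$ is adapted, then $\con(Y,\mc F_B)\geq\min\beta(Q)-O(1)$, where $Q$ runs over the test cells that are not null.
\end{proposition}

\begin{proof}
Stratify by $\psi_\lambda$, pass to fibers over the Chow variety, and stratify these by cells. This reduces us to the sets $P_Z^\circ$. Next pass to fibers of the map to $\Pic^0(C)$ in Proposition \ref{prop.pic}. Both bases have bounded dimension. We are left with sets $P^\circ$, where $P\subset P_Z$ is a slice. By Propositions \ref{prop.free} and \ref{prop.pic}, $\mc F_B=\sgn[2r-k]$ on $P^\circ$ for a constant $r$.

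Apply Lemma \ref{lem.sieve} to the complex $\sgn[2r-k]$ on all of $P$. Each enlargement is $P\cap Q$ for a test cell $Q$. If $Q$ is null, then $P\cap Q$ has no compactly supported sign cohomology. In the second null case this uses $\Pic^0(C)=0$, which gives $P\cap Q=Q$. In general, the same two propositions give
\[ r\geq\sum_{\Gamma\subset C}r_\Gamma+(n+1)\Big(k_0+\sum_{\Gamma\text{ new}}k_\Gamma\Big)-O(1). \]
Together with \eqref{eq.slice}, this yields $\con(P\cap Q,\sgn[2r-k])\geq\beta(Q)-O(1)$.
\end{proof}

\section{Stability in the linear range}\label{s.stability}

In this section we prove Theorem \ref{thm.A}. We compare $T_k$ first with the stable homology and then with $H_\bullet(U)$.

\subsection{Graded pieces}

\begin{proposition}\label{prop.graded}
For $k\leq ned/2+O(1)$, the cone of $\theta_k$ has connectivity at least $ned-O(1)$.
\end{proposition}

\begin{proof}
It suffices to prove this bound for $\con(Y_\lambda,\mc F^\st)$ and $\con(Y_\lambda,\mc F_\emptyset)$.

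For $\mc F^\st$, Lemma \ref{lem.sieve} with $C=\emptyset$ reduces us to cells along non-empty curves $D$ whose components are all $\lambda$-heavy. By Lemma \ref{lem.leaf} we may assume $\deg D\geq e$. Then \eqref{eq.slice} gives connectivity at least $2n\sum k_\Gamma-O(1)\geq ned-O(1)$.

For $\mc F_\emptyset$, first consider the adapted set $Y_\lambda\setminus Y_{\mu_n}$. In a test cell, all components of $D\neq\emptyset$ are $\lambda$-heavy, and those in $C$ have $2k_\Gamma\leq nd_\Gamma+O(1)$. For $\Gamma\subset C$ we have
\[ \beta_\Gamma=\min\big(2d_\Gamma+2(n-2)k_\Gamma,\ 2nd_\Gamma-2k_\Gamma\big)\geq nd_\Gamma-O(1). \]
The same bound holds for new components. A test cell that is not null has $\deg D\geq e$, so Proposition \ref{prop.estimate} applies.

It remains to treat $Y_{\mu_n}$. Lemma \ref{lem.sieve} with $\mu=\mu_n$ reduces us to a cell $R$ along a non-empty curve $S$ whose components are all $\mu_n$-heavy. For $Z\in R$, every section singular on $Z$ is singular along $S$, by Proposition \ref{prop.free}(2); if $n=1$ it is zero. So $V(Z,\emptyset)$ depends only on $Z\setminus S$. Thus $R\Gamma_c(R,\mc F_\emptyset)$ has $R\Gamma_c(\prod\Conf^{k_\Gamma}(\Gamma^\circ),\sgn)$ as a tensor factor, and vanishes if $\deg S<e$. If $\deg S\geq e$, apply Proposition \ref{prop.estimate} to the adapted set $R$. We have $r_\Gamma\geq nd_\Gamma-O(1)$ for $\Gamma\subset S$, so every test cell has $\beta\geq2ned-2k-O(1)\geq ned-O(1)$.
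\end{proof}

\subsection{The truncation error}\label{ss.truncation}
The error term $T_k(\Sigma)$ need not be highly connected. We show instead that a bounded power of $\tau$ kills its homology in a range. Let $(K,\eta)$ be one of the following pairs:
\begin{enumerate}
\item[(a)] $(\lceil ned/2\rceil,\ ned)$;
\item[(b)] $(\lceil8d/5\rceil,\ 3nd+d/5)$, when $(X,\mc L)=(\PP^n,\mc O(1))$, $n\geq2$ and $e=3$.
\end{enumerate}
Call a complex \emph{negligible} if its connectivity is at least $\eta-O(1)$.

\begin{proposition}\label{prop.truncate}
There is a bounded $b\geq0$ such that, for $i\leq\eta-O(1)$, the map $H_i(U)\to H_i(T_{K+b})$ is injective, and $H_i(U)$ and $H_i(T_{K+b})$ have the same image in $H_i(T_K)$.
\end{proposition}

\begin{proof}
Let $I'$ be the variety of pairs $(\gamma,f)$, where $\gamma$ is a non-zero effective $1$-cycle of degree at most $E$ and $f\in V$ has multiplicity at least $\sigma$ along its support. The projection $\pi':I'\to V$ is proper. Let $V^\circ$ be the complement of its image, and let $\mc S'_j,\mc A'_j$ be the complexes attached to $\pi'$ in \S\ref{ss.tower}.

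\emph{Step 1. Let $\mc M$ be a complex on $V$ in degrees at most $(2n+1)\alpha d$. Then the cone of $\langle\mc M\rangle_{V^\circ}\to\langle\mc M\otimes\mc S'_p\rangle_V$ is negligible.}

Suppose $\mc S'_p$ has a non-zero stalk at $f\notin V^\circ$. The fiber of $\pi'$ then has more than $p$ points. By the choice of $p$, the section $f$ vanishes on at least $(n+1)\alpha$ integral curves of degree at most $E$. Such $f$ lie in codimension at least $(n+1)\alpha d-O(1)$. Since $\mc S'_p$ lies in bounded degrees, the cone has connectivity at least $\alpha d-O(1)$, and $\alpha d\geq\eta$.

\emph{Step 2. The complex $A_k(V^\circ)$ is negligible for $K\leq k\leq\alpha d$.}

Put $Y=\Conf^k(X)\setminus Y_{\mu_\sigma}$. By Proposition \ref{prop.free}(2), any $k$ singular points of an $f\in V^\circ$ form a set in $Y$. Apply Step 1 to the compactly supported direct image of $\sgn[-k]$ from $\{(Z,f):Z\in Y,\ f\in V(Z,\emptyset)\}$, which agrees with $\mc A_k$ on $V^\circ$. The complex $\mc S'_p$ is an iterated extension of summands of $R(\pi')^j_*\Ql[-j]$ with $j\leq p$. Passing to fibers over $(\gamma_1,\dots,\gamma_j)$, it suffices to show that $R\Gamma_c(Y,\mc F_B)$ is negligible for every $B$.

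The set $Y$ is adapted, and in a test cell $2k_\Gamma\leq\sigma d_\Gamma+O(1)$ for $\Gamma\subset C$. We claim that for all $\Gamma\subset D$,
\begin{equation}\label{eq.beta} \beta_\Gamma\geq\max\big(nd_\Gamma,\ (n-1)d_\Gamma+2k_\Gamma\big)-O(1). \end{equation}
This is read off from the following table, whose entries are up to $O(1)$.
\[ \begin{array}{l|l|l}
\text{case}&\beta_\Gamma&\text{range}\\\hline
\Gamma\text{ new}&2nk_\Gamma&2k_\Gamma\geq d_\Gamma\\
\Gamma\subset C,\ n\leq2&2d_\Gamma+2(n-2)k_\Gamma&2k_\Gamma\leq d_\Gamma\\
\Gamma\subset C,\ \Gamma\not\subset B,\ n\geq3&2d_\Gamma+2(n-2)k_\Gamma&d_\Gamma\leq2k_\Gamma\leq2d_\Gamma\\
\Gamma\subset B,\ n\geq3&2nd_\Gamma-2k_\Gamma&k_\Gamma\leq d_\Gamma
\end{array} \]
Hence $\beta(Q)\geq\max(nd\deg D,\ (n-1)d\deg D+2k)-O(1)$. By Proposition \ref{prop.estimate} this settles case (a), and the test cells with $\deg D\geq3$ in case (b).

In case (b), let $Q$ be a test cell with $\deg D\leq2$ that is not null. Every $\Gamma^\circ$ is $\Aff^1$ or $\PP^1$, so all $k_\Gamma\leq2$. Thus $D=B$ and $k_0=k-O(1)$. If $D$ were empty or a line, $H_c^\bullet(\PP^n\setminus D)$ would lie in even degrees and $Q$ would be null. So $\deg D=2$. Up to $O(1)$, $\beta(Q)$ is then at least $2k+4d$ if $n=2$, and at least $2k+4nd$ if $n\geq3$. Both exceed $\eta$.

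\emph{Step 3. The complex $T_k(\Sigma\cap V^\circ)$ is negligible for $K\leq k\leq\alpha d$.}

By Step 2 and \eqref{eq.koszul}, we may take $k=\alpha d$. Fix $C=\Hv_\lambda(Z)$ and a cell along it. The pairs $(Z,f)$ with $Z\in Y$ in this cell and $f\in V(Z,\emptyset)$ have dimension at most
\[ N-\sum(r_\Gamma-k_\Gamma)-k_0+O(1)\leq N-k+O(1), \]
by \eqref{eq.beta}. Letting $C$ vary adds $O(1)$. So the locus in $V^\circ$ where $\Conf^k(\Sing f)$ has dimension $j\geq0$ has codimension at least $k+j-O(1)$. On $\Sigma$ the stalk of $\mc S_k$ is a summand of that of $\mc A_k$. It vanishes if $\Conf^k(\Sing f)$ is empty, and otherwise lies in degrees at most $k+2j$. The connectivity is therefore at least $k-O(1)$.

\emph{Step 4. The map $\epsilon$ vanishes on each of boundedly many strata of $I'$.}

Stratify the Chow variety, independently of $d$, so that after a finite radicial base change the supports form flat families of reduced curves. Let $g:\mc C\to S$ be the resulting family over a reduced stratum $S$ of $I'$. There is a line bundle on $\mc C$ of positive relative degree, with a section whose zero locus $\mc Z$ consists of singular points of $f$. For $n\neq2$, take the zero section of $\mc L$. For $n=2$, take the section of $\mc L^d(-\mc C)|_{\mc C}$ defined by $f$. Its Chern class with support in $\mc Z$, followed by the trace, gives on $S$ a map
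\[ R\pi_*\Ql\to Rg_*(\Ql)_{\mc Z}\to Rg_*\Ql(1)[2]\to\Ql. \]
The composite with the unit is multiplication by the degree. So the unit splits, and $\epsilon|_S=0$.

\emph{Step 5. Conclusion.}

Consider the complexes $\mc N$ on $V$ for which a bounded power of $\tau$ is zero on the homology of the tower $\langle\mc S_\bullet\otimes\mc N\rangle_\Sigma$. This property passes to shifts, summands and extensions. By Step 4 and the projection formula, it holds for $R(\pi')^j_*\Ql$ with $1\leq j\leq p$. It therefore holds for the fiber $\mc N$ of $\mc S'_p\to\mc S'_0=\Ql$.

By Steps 1 and 3, $\langle\mc S_K\otimes\mc S'_p\rangle_\Sigma$ is negligible. Hence $H_i(T_K(\Sigma))$ injects into $H_{i-1}\langle\mc S_K\otimes\mc N\rangle_\Sigma$ for $i\leq\eta-O(1)$. It follows that $\tau^b:H_i(T_{K+b}(\Sigma))\to H_i(T_K(\Sigma))$ is zero in this range, for a bounded $b$. Both assertions now follow from the long exact sequences of \eqref{eq.excision}.
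\end{proof}

\subsection{Proof of Theorem \ref{thm.A}}
Take $(K,\eta)$ as in (a), and let $i\leq ned-O(1)$. By Proposition \ref{prop.graded} and the bound $\con\Sym^kW\geq2k-1$, the maps \eqref{eq.compare} identify $H_i(T_{K+b})$ and $H_i(T_K)$ with $H_i(\Sym W)$, and $\tau^b$ is an isomorphism between them. By Proposition \ref{prop.truncate}, $H_i(U)\to H_i(\Sym W)$ is an isomorphism. Up to non-zero scalars on the summands, its transpose is $\Phi$.

If $\mc L$ is very ample, a curve of degree at most two is a line, a smooth conic or a pair of lines. So we may take $e=3$. \qed

\section{The first unstable cohomology for projective space}\label{s.unstable}

In this section we prove Theorem \ref{thm.B}. Let $X=\PP^n$ with $n\geq2$, let $\mc L=\mc O(1)$, and let $n+1<k\leq5d/3$. We can no longer afford errors of size $O(1)$, so we compute $A_k$ exactly, using linear relations among the conditions.

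\subsection{Spaces of relations}
Put $\Rel(Z)=\ker(J_Z^\vee\to V^\vee)$. The \emph{support} $Z_\phi$ of a relation $\phi$ is the set of $z\in Z$ at which its component is non-zero. Let $\mc T$ be the variety of reduced plane cubics in $\PP^n$. It is smooth and irreducible of dimension $t=3n+3$. Let $\mc R_k$ be the variety of triples $(C,Z,\phi)$, where $C\in\mc T$, $Z\in\Conf^k(\PP^n)$, and $\phi\in\Rel(Z)$ is supported on $C$ but on no curve of degree at most two. All spaces over $\Conf^k(\PP^n)$ carry the coefficient system $\sgn$, which we now omit.

\begin{lemma}\label{lem.relations}
We have $A_k\cong R\Gamma_c(\mc R_k)((n+1)k)[(2n+1)k]$.
\end{lemma}

\begin{proof}
We begin with an elementary form of Fourier duality. The variety of $(Z,f,\phi)$ with $f\in V$, $\phi\in J_Z^\vee$ and $\phi(f)=1$ is an affine space bundle in two ways. It has rank $(n+1)k-1$ over $\{(Z,f):f\notin V(Z,\emptyset)\}$, and rank $N-1$ over $\{(Z,\phi):\phi\notin\Rel(Z)\}$. Since $k>n+1$, \eqref{eq.sign} shows that $R\Gamma_c$ vanishes on $\Conf^k(\PP^n)$ and on vector bundles over it. Excision gives the formula with $\mc R_k$ replaced by the space of all non-zero relations.

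For $\phi\neq0$ put $C(\phi)=\Hv_\lambda(Z_\phi)$. It contains $Z_\phi$, by Proposition \ref{prop.free}(1) applied to $Z_\phi$. It has degree at most three, since $k\leq5d/3$. By B\'ezout, any curve of degree at most three containing $Z_\phi$ contains $C(\phi)$. The condition that $Z_\phi$ lie in the support of a cycle is closed. So the loci $\deg C(\phi)\leq j$ are closed, and on their differences $C(\phi)$ defines, up to universal homeomorphism, a map to a Chow variety.

Stratify the fiber over $C$ by the cells along $C$. Only cells on which all components are $\lambda$-heavy occur. The fiber over $Z$ is
\begin{equation}\label{eq.arrangement} \Rel(Z\cap C)\setminus\bigcup_{C'\subsetneq C}\Rel(Z\cap C'), \end{equation}
where $C'$ runs over subcurves. These subspaces are closed under intersection. By Proposition \ref{prop.pic}(1), those with $C'\neq C$ form vector bundles over the cell. If $H^1(\mc O_C)=0$, so does $\Rel(Z\cap C)$, and the fiber over $C$ contributes zero by Lemma \ref{lem.leaf} and Mayer--Vietoris. The only reduced curves of degree at most three with $H^1(\mc O_C)\neq0$ are the plane cubics.
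\end{proof}

\subsection{Stratification by the type of the cubic}
A reduced plane cubic is of one of three kinds. Write $r$ for its number of components and $s$ for the codimension of its type in $\mc T$.
\begin{enumerate}
\item It is smooth, and $s=0$.
\item It is nodal of type $I_s$, with $s\in\{1,2,3\}$ nodes and $r=s$. All $\Gamma^\circ$ are $\Gm$.
\item It is \emph{additive}: a cuspidal cubic, a conic with a tangent line, or three concurrent lines. It has one singular point, and $s=r+1$.
\end{enumerate}
Stratify $\mc R_k$ by the type of $C$, by $m=|Z\cap C|$, and by $v=|Z\cap\Sing C|$. Put $\delta=2m-3d$. Let $\VV$ be the local system of $H^1$ of the universal cubic over the locus $\mc T^\sm$ of smooth cubics. Its geometric monodromy is Zariski dense in $\mathrm{SL}_2$ \cite[3.5.5]{Del80}.

\begin{proposition}\label{prop.strata}
A non-empty stratum has $m\geq m_0$. Its contribution to $A_k$ has connectivity at least
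\[ i_0+2(n-2)(m-m_0)+(k-m)+y, \]
where $y=0$ if $C$ is smooth or $\delta=v=0$, and $y=2s-r-v\geq0$ otherwise.
\end{proposition}

\begin{proof}
Suppose first that $k=m$, so $Z\subset C$. Put $\mc I=\mc I_Z^2\mc O_C(d)$. All components are heavy and $k\leq5d/3$, so $|Z\cap\Gamma|\leq2d_\Gamma/3+O(1)$. By Lemma \ref{lem.vanish} with $\mc J=\mc I_C$ and $j=1$, the forms vanishing on $C$ surject onto the kernel of $J_Z\to H^0(\mc O_C(d)/\mc I)$. Hence
\begin{equation}\label{eq.duality} \Rel(Z)=H^1(C,\mc I)^\vee=\Hom(\mc I,\omega_C),\qquad\omega_C\cong\mc O_C. \end{equation}
View $\phi$ as a rational section of $\omega_C(-d)$. Its support is its set of poles. If it is non-zero on $\Gamma$, it has at least $d_\Gamma/2-O(1)$ poles there. Thus \eqref{eq.arrangement} consists of the injective maps $\phi:\mc I\to\mc O_C$.

The cokernel of such a map has length $-\chi(\mc I)=\delta+v$. It is non-zero at the $v$ points where $\mc I$ is not invertible. So $\delta\geq0$, that is, $m\geq m_0$. Put $h=\dim\Rel(Z)$. If $\delta+v>0$, then $\mc I$ is isomorphic to a proper ideal, so $H^0(\mc I)=0$ and $h=\delta+v$. This is the least possible value on the cell, and the subspaces removed in \eqref{eq.arrangement} have constant dimension. So \eqref{eq.arrangement} is non-empty, with $h=\delta+v$, over the entire cell. If $\delta=v=0$, then \eqref{eq.arrangement} is non-empty exactly over the slice $\mc O_C(2Z)\cong\mc O_C(d)$, and $h=1$ there.

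By Mayer--Vietoris, the compactly supported cohomology sheaves of the family \eqref{eq.arrangement} are iterated extensions of constant sheaves on each connected component of this cell or slice. They lie in degrees at most $2h$. By Lemma \ref{lem.cancel}, the fiber of the stratum over $C$ has cohomology in degrees at most $2h+m-v+r$.

For singular $C$, this is at most $m+2\delta+2s-y$, except in type $I_1$ with $\delta=v=0$. In that case the slices are the fibers of $Z\mapsto\prod z^2$ on $\Conf^m(\Gm)$. They are all isomorphic by scaling. The perverse bound in Lemma \ref{lem.cancel} gains one degree on a general fiber, hence on all of them. So every stratum with $C$ singular has cohomology in degrees at most
\begin{equation}\label{eq.topdegree} 2t+m+2\delta-y. \end{equation}

For smooth $C$, \eqref{eq.sign} shows that the cohomology of $\Conf^m(C)$ is
\begin{equation}\label{eq.elliptic} \Sym^{m-1}\VV,\qquad\Sym^m\VV\oplus\Sym^{m-2}\VV(-1),\qquad\Sym^{m-1}\VV(-1) \end{equation}
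in degrees $m-1$, $m$ and $m+1$. A fiber $F$ of $C^m\to\Pic^m(C)$ is a torsor under an abelian variety, and $H^\bullet(C^m)\cong H^\bullet(C)\otimes H^\bullet(F)$ equivariantly for permutations. So $H^\bullet(F)[\sgn]$ is $\Sym^{m-1}\VV$, in degree $m-1$. It follows that the top cohomology sheaf of the stratum over $\mc T^\sm$ lies in degree $m+2\delta+1$ and equals
\begin{equation}\label{eq.topsheaf} \Sym^{m-1}\VV(-1-\delta)\quad(\delta>0),\qquad\Sym^{m-1}\VV(-1)\otimes\varpi_*\Ql\quad(\delta=0). \end{equation}
Here $\varpi$ is the finite flat cover parametrizing square roots of $\mc O_C(d)$. All the cohomology sheaves are built, generically, from large symmetric powers of $\VV$ tensored with local systems of finite monodromy. So their $H_c^{2t}$ vanishes, and \eqref{eq.topdegree} holds with $y=0$.

If $k>m$, the fibers acquire a factor $\Conf^{k-m}(\PP^n\setminus C)$, with cohomology in degrees at most $2n(k-m)$. Over $\mc T^\sm$ its constituents are $\VV$ or constant, so $H_c^{2t}$ still vanishes. By Lemma \ref{lem.relations}, the connectivity is at least $2nm-2t-2\delta+(k-m)+y$, which is the stated bound.
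\end{proof}

\subsection{The first unstable graded piece}
Now take $k=m_0$, so that $m=m_0$ and $\delta\in\{0,1\}$. Write $\mc R=\mc R_m$ and $q=2t+m+2\delta$. Then $H_{i_0}(A_m)=H_c^q(\mc R)((n+1)m)$, and each stratum has cohomology in degrees at most $q-y$. Let $\mc R^\sm$ be the open stratum over $\mc T^\sm$, and $\mc R^{s,v}$ the stratum of type $I_s$ with the given $v$.

These spaces are defined over the prime field, and $H_c^j$ has weights at most $j$ \cite{Del80}. So the weight $j$ part of $H_c^j(\mc R^\sm)$ injects into that of $H_c^j(\mc R)$.

Let $w_j$ be the dimension of the weight $j+1$ part of $H^1(\mc T^\sm,\Sym^j\VV)$. The Legendre family, or the Hesse family in characteristic two, is a finite \'etale cover of $\mc M_{1,1}$ that factors through the Jacobian map $\mc T^\sm\to\mc M_{1,1}$. Pullback along this map is therefore injective, and
\begin{equation}\label{eq.cusp} S[j+2]\subset H^1(\mc M_{1,1},\Sym^j\VV)\subset H^1(\mc T^\sm,\Sym^j\VV). \end{equation}
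In particular $w_j>0$ for large even $j$.

\begin{proposition}\label{prop.first}\hfill
\begin{enumerate}
\item If $d\equiv2,3\bmod4$, then $S[m+1](-t-\delta)$ is a subquotient of $H_c^q(\mc R)$.
\item If $d\equiv0\bmod4$, then $\Ql(-t-3)$ is a quotient of $H_c^q(\mc R)$.
\item If $d\equiv1\bmod4$, then $H_c^q(\mc R)=0$, and the weight $q-1$ part of $H_c^{q-1}(\mc R)$ has dimension at least $w_m+w_{m-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Here $m$ is odd. The group $H_c^q(\mc R^\sm)$ is $H_c^{2t-1}$ of \eqref{eq.topsheaf}, and $\Ql$ is a summand of $\varpi_*\Ql$. By \eqref{eq.cusp} and Poincar\'e duality, this group has the quotient $S[m+1](-t-\delta)$. That quotient is pure of weight $q$, so it survives in $H_c^q(\mc R)$.

For the other parts we describe $\mc R^{s,s}$. By \eqref{eq.sign}, the top cohomology of a cell containing all the nodes is spanned by
\begin{equation}\label{eq.generator} z_1\cdots z_s\prod_\Gamma\xi_\Gamma^{k_\Gamma-1}\zeta_\Gamma. \end{equation}
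Here the $z_i$ are the degree zero classes of the nodes, and $\xi_\Gamma$ and $\zeta_\Gamma$ span $H_c^1(\Gamma^\circ)$ and $H_c^2(\Gamma^\circ)$. The $z_i$ anticommute, as do the $\zeta_\Gamma$. Exchanging the two ends of $\Gamma^\circ$ negates $\xi_\Gamma$. For $s=3$, \eqref{eq.duality} becomes $\Rel(Z)=\bigoplus_\Gamma H^0(\PP^1,\mc O(2k_\Gamma+2-d))$. So an injective $\phi$ exists exactly when all $2k_\Gamma\geq d-2$. For odd $d$ this forces $\delta\geq3$, so $\mc R^{3,3}$ is empty. For even $d$ it means that all $k_\Gamma=d/2-1$.

(2) The exponents $k_\Gamma-1$ are even, and monodromy permutes the lines and the nodes of a triangle with the same sign. So \eqref{eq.generator} is invariant, and $H_c^q(\mc R^{3,3})=\Ql(-t-3)$. The twist consists of $t-3$ from the base, $3$ from the $\zeta_\Gamma$, and $3$ from $\Rel(Z)$.

The union of $\mc R^{3,3}$ with the additive strata having $v=1$ is closed in $\mc R$. Those strata have $y\geq2$, so the union has the same $H_c^q$ as $\mc R^{3,3}$. Its complement has no $H_c^{q+1}$. Hence $H_c^q(\mc R)$ surjects onto $\Ql(-t-3)$.

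(3) Here $m$ is even and $\delta=1$. Odd symmetric powers of $\VV$ have no compactly supported cohomology on $\mc T^\sm$. Indeed, fixing the plane and the $j$-invariant leaves a $\mathrm{PGL}_3$-orbit, whose finite stabilizer contains an element acting by $-1$ on $\VV$. Now $\mc R^\sm$ is a $\Gm$-bundle over the relative configuration space. By \eqref{eq.elliptic}, $H_c^q(\mc R^\sm)=0$ and
\[ H_c^{q-1}(\mc R^\sm)=H_c^{2t-1}\big(\mc T^\sm,\Sym^m\VV\oplus\Sym^{m-2}\VV(-1)\big)(-1). \]
This proves the second assertion.

The other strata with $y=0$ are $\mc R^{1,1}$ and $\mc R^{2,2}$. Monodromy exchanging the two nodes in type $I_2$ multiplies \eqref{eq.generator} by $-(-1)^{m-4}=-1$, so $H_c^q(\mc R^{2,2})=0$. The union $\mc R^{1,1}\cup\mc R^{2,1}$ is open in the closed set $\{v\geq1\}$. It remains to show that its $H_c^q$ vanishes, or equivalently that the connecting map $H_c^{q-1}(\mc R^{2,1})\to H_c^q(\mc R^{1,1})$ is surjective.

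Let $\mc P$ be the variety of pairs $(C,z)$ with $C$ of type $I_1$ or $I_2$ and $z$ a node. It is smooth of dimension $t-1$. Let $\mc Z\to\mc P$ have fibers $\Conf^{m-1}(C\setminus z)$, and write $\mc Z=\mc Z_1\sqcup\mc Z_2$ according to type. On $\mc R^{2,1}$, the space \eqref{eq.duality} consists of the sections of a line bundle on the normalization of $C$ at $z$, with degrees $2k_\Gamma+1-d_\Gamma$. These are non-negative with sum $1$. So $k_\Gamma=(d-1)/2$ on the line and $k_\Gamma=d$ on the conic. Conversely, an injective $\phi$ exists for these values. They define an open subset $\mc Z_2'\subset\mc Z_2$.

Up to universal homeomorphism, $\mc R^{1,1}\cup\mc R^{2,1}$ is thus a fiberwise dense open subset of a rank two vector bundle over the open set $\mc Z_1\cup\mc Z_2'$. In type $I_2$, each $H_c^1(\Gamma^\circ)$ maps isomorphically to $H_c^1(C\setminus z)$, and the two $\zeta_\Gamma$ form a basis of $H_c^2(C\setminus z)$. So the inclusion $\mc Z_2'\subset\mc Z_2$ is an isomorphism on top fiberwise cohomology. Our connecting map is therefore identified with
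\[ H_c^{q-5}(\mc Z_2)\to H_c^{q-4}(\mc Z_1). \]

Suppose this is not surjective. Choose a functional on $H_c^{q-4}(\mc Z)$ that is non-zero on the image of $H_c^{q-4}(\mc Z_1)$. Let $\mc M$ be the compactly supported direct image of $\Ql$ for the family $C\setminus z$ over $\mc P$. Since $q-4=2\dim\mc P+m$, Verdier duality turns the functional into a map $\Lambda^{m-1}\mc M\to\Ql[-m]$. This map is non-zero on every stalk of type $I_1$.

Restrict to the pencil $x_0x_1x_2=x_0^3+ax_1^3$, for $a\in\Aff^1$, with $z=[0:0:1]$. In the coordinates $x=x_0/x_1$ and $x'=x_2/x_1-x^2$, the family $C\setminus z$ is the map $\Aff^2\to\Aff^1$ given by $a=xx'$. The lowest cohomology sheaf of $\mc M$ is constant, which gives $\xi:\Ql[-1]\to\mc M$. The section $x=1$ gives a Gysin map $\zeta:\Ql[-2]\to\mc M$. The composite
\[ \mc M[1-m]\xrightarrow{\ \wedge\,\xi^{m-3}\zeta\ }\Lambda^{m-1}\mc M\to\Ql[-m] \]
is, after a shift and a non-zero scalar, a retraction of $\xi$. So $H_c^2(\Aff^1,\Ql)\neq0$ is a summand of $H_c^3(\Aff^1,\mc M)=H_c^3(\Aff^2,\Ql)=0$, a contradiction.
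\end{proof}

\subsection{Proof of Theorem \ref{thm.B}}
Take $(K,\eta)$ as in case (b) of \S\ref{ss.truncation}. For large $d$ we have $m_0<K\leq K+b\leq5d/3$, and Proposition \ref{prop.truncate} applies to all $i\leq i_0+1$.

No curve is heavy for a set of at most $n+1$ points. So $T_{n+1}\cong\Sym W$, which lies in homological degrees at most $(n+1)^2$. By Proposition \ref{prop.strata}, $A_k=0$ for $n+1<k<m_0$, and $\con A_k\geq i_0$ for $m_0\leq k\leq K+b$. The maps $H_i(T_k)\to H_i(T_{k-1})$ for $n+1<k\leq K+b$ are therefore bijective for $i<i_0$ and surjective for $i=i_0$. By Proposition \ref{prop.truncate}, $\Phi$ is an isomorphism in degrees below $i_0$, and $H_{i_0}(U)$ surjects onto $H_{i_0}(T_{m_0})=H_{i_0}(A_{m_0})$. Part (1) follows from Proposition \ref{prop.first}(1) and (2), after twisting by $(n+1)m_0$ and dualizing.

Let $d\equiv1\bmod4$ and $n\geq3$. Propositions \ref{prop.strata} and \ref{prop.first}(3) give $\con A_k\geq i_0+1$ for $m_0\leq k\leq K+b$, and $H_{i_0+1}(A_{m_0})\neq0$. The same argument gives $u(n,d)=i_0+1$.

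Finally let $d\equiv1\bmod4$ and $n=2$. Consider the graded pieces of weight $-(i_0+1+m_0)$. That of $H_{i_0+1}(T_{m_0})$ has dimension at least $w_{m_0}+w_{m_0-2}$. The obstructions to lifting it to $T_{K+b}$ lie in $H_{i_0}(A_k)$ for $k>m_0$. That group has weights at most $-(i_0+k)$, so only $k=m_0+1$ matters.

For this $k$, only strata with $m=k$ and $y=0$ contribute to degree $i_0$. The singular ones have $v=r=s$. By \eqref{eq.generator} their top compactly supported cohomology has bounded weight, while the weight in question corresponds to $2t+m+2\delta$. The smooth stratum contributes dimension at most $w_{m_0}$, by \eqref{eq.topsheaf}. Since $w_{m_0-2}>0$, the map $H_{i_0+1}(T_{K+b})\to H_{i_0+1}(T_{m_0})$ is non-zero. By Proposition \ref{prop.truncate}, $H_{i_0+1}(U)\neq0$, so $u(2,d)\leq i_0+1$. \qed

\begin{thebibliography}{Del80}

\bibitem[Aum]{Aum} A.~Aumonier, \emph{An h-principle for complements of discriminants}, Geom. Topol. \textbf{29} (2025), 1441--1488.

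\bibitem[IB20]{IB20} I.~Banerjee, \emph{Stable cohomology of discriminant complements for an algebraic curve}, arXiv:2010.14644.

\bibitem[IB24]{IB24} I.~Banerjee, \emph{Error terms for the motives of discriminant complements and a Cayley-Bacharach theorem}, arXiv:2403.07272.

\bibitem[OB]{OB} O.~Banerjee, \emph{Filtration of cohomology via symmetric semisimplicial spaces}, arXiv:1909.00458.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{The pro-\'etale topology for schemes}, Ast\'erisque \textbf{369} (2015).

\bibitem[DH]{DH} R.~Das and S.~Howe, \emph{Cohomological and motivic inclusion-exclusion}, arXiv:2204.04165.

\bibitem[Del69]{Del69} P.~Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp.~355 (1969).

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

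\bibitem[Gro]{Gro} A.~Grothendieck, \emph{Techniques de construction et th\'eor\`emes d'existence en g\'eom\'etrie alg\'ebrique IV: les sch\'emas de Hilbert}, S\'eminaire Bourbaki, exp.~221 (1961).

\bibitem[Kat]{Katz} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies \textbf{139}, Princeton, 1996.

\bibitem[Loo]{Loo} E.~Looijenga, \emph{Cohomology of $\mc M_3$ and $\mc M_3^1$}, Contemp. Math. \textbf{150} (1993).

\bibitem[PS]{PS} C.~Peters and J.~Steenbrink, \emph{Degeneration of the Leray spectral sequence for certain geometric quotients}, Mosc. Math. J. \textbf{3} (2003).

\bibitem[Saw]{Saw} W.~Sawin, \emph{Square-root cancellation for sums of factorization functions over squarefree progressions in $\mathbb F_q[t]$}, arXiv:2102.09730.

\bibitem[Tom]{Tom} O.~Tommasi, \emph{Stable cohomology of spaces of non-singular hypersurfaces}, Adv. Math. \textbf{265} (2014).

\bibitem[VW]{VW} R.~Vakil and M.~M.~Wood, \emph{Discriminants in the Grothendieck ring}, Duke Math. J. \textbf{164} (2015).

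\bibitem[Vas]{Vas} V.~A.~Vassiliev, \emph{How to calculate homology groups of spaces of nonsingular algebraic projective hypersurfaces}, Proc. Steklov Inst. Math. \textbf{225} (1999).

\end{thebibliography}

\end{document}
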